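\documentclass{amsart}
\usepackage{amsfonts,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fE}{\mathfrak E}
\newcommand{\fS}{\mathfrak S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbK}{\mathbb K}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\begin{document}

\title[Levi decomposition of analytic Lie algebras and foliations]
{Levi decomposition of analytic Lie algebras and singular foliations}
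\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that closed Lie algebras of analytic germs have convergent Levi factors, unique up
to inner automorphisms. This applies to singular foliations, and to Poisson structures and
Lie--Rinehart algebras on arbitrary analytic spaces. For smooth singular foliations, we show
that the Levi normal form always exists precisely when the Levi factor is compact.
\end{abstract}
\maketitle

\section{Introduction}

A Poisson structure, a Lie algebroid or a singular foliation gives rise, at a fixed point, to
an infinite-dimensional Lie algebra of germs. The Levi--Malcev theorem applies to its jets of
each finite order, and in the limit it produces a Levi factor made of formal power series.
This was shown by Cerveau \cite{Cerveau} for singular foliations and by Wade \cite{Wade} for
Poisson structures. The hard question is convergence. Extending Conn's linearization theorem
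\cite{Conn}, Zung \cite{Zung} constructed an analytic Levi factor for Poisson structures and
Lie algebroids on $(\bbK^n,0)$, $\bbK=\bbR$ or $\bbC$, and recorded the case of singular
foliations as an open problem. The later treatments \cite{LR,LLR} of that case are still
formal. We will prove a Levi--Malcev theorem which covers all three structures, allows the
underlying space to be singular, and needs no module structure.

Let $\cA$ be an analytic local algebra, i.e. a quotient of the ring
$\bbK\{z_1,\dots,z_n\}$ of convergent series by a proper ideal, and let $\fm$ be its maximal
ideal. A subspace $N\subset\cA$ is \emph{closed} if $N=\bigcap_k(N+\fm^k)$. Ideals are
closed, by Krull's theorem. By an \emph{analytic Lie algebra} in $\cA$ we mean a closed
subspace $\fL\subset\fm$, with a Lie bracket and a representation $a\mapsto X_a$ by
derivations of $\cA$ preserving $\fm$, such that:
\begin{enumerate}
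\item[(A1)] $[a,b]=X_ab$ for all $a,b\in\fL$;
\item[(A2)] for every $k$ there is $k'$ such that $X_a(\fm)\subset\fm^k$ for all
$a\in\fL\cap\fm^{k'}$.
\end{enumerate}
The model is $\fL=\fm$ with a Poisson bracket and $X_a=\{a,\cdot\}$. The subspaces
$\fL_k=\fL\cap\fm^k$ are ideals of finite codimension in $\fL$. The time-one flow of $X_a$ is
an automorphism $\exp X_a$ of $\cA$. We call an automorphism of $\cA$ \emph{inner} if it is
the $\fm$-adic limit of products $\exp X_{a_l}\cdots\exp X_{a_0}$ with $a_l\in\fL$ and
$a_l\to0$. Inner automorphisms preserve $\fL$ and its bracket.

\begin{thm}\label{thm:main}
Let $\fL$ be an analytic Lie algebra in $\cA$, and $\fg$ a semisimple Lie algebra over
$\bbK$.

{\rm(a)} For every $k$, every homomorphism $\fg\to\fL/\fL_k$ lifts to a homomorphism
$\fg\to\fL$.

{\rm(b)} Let $\sigma:\fg\to\fL$ be a homomorphism and $N\subset\fm$ a closed subspace
invariant under $X_{\sigma(\fg)}$. Then $N\to N/(N\cap\fm^k)$ has a $\fg$-equivariant section
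for every $k$. In particular, $\fg$ acts linearly on suitable generators of $\fm$.

{\rm(c)} If two homomorphisms $\sigma,\sigma':\fg\to\fL$ induce the same representation on
$\fm/\fm^2$, then $\sigma=\Phi\circ\sigma'$ for an inner automorphism $\Phi$ tangent to the
identity. It is the limit of compositions of flows which converge uniformly near the origin.
\end{thm}

Consider the image of $\fL$ in $\mathfrak{gl}(\fm/\fm^2)$, and let $\mathfrak R\subset\fL$ be
the preimage of its radical. For large $k$, the ideal $\mathfrak R$ contains $\fL_k$ and
$\mathfrak R/\fL_k$ is the radical of $\fL/\fL_k$. By (a) and Levi's theorem, $\mathfrak R$
has a complementary semisimple subalgebra in $\fL$. By (c) and Malcev's theorem, any two such
Levi factors are conjugate by an inner automorphism. For Poisson structures we obtain:

\begin{thm}\label{thm:Poisson}
Let $\cA$ be any analytic local algebra, with a Poisson bracket such that
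$\{\fm,\cA\}\subset\fm$. Let $\fm/\fm^2=\fg\ltimes\fr$ be a Levi decomposition, and fix bases
of $\fg$ and $\fr$. These bases have representatives $x_i,y_j\in\fm$ such that
\[
\{x_i,x_j\}=\sum_k c_{ij}^kx_k,\qquad \{x_i,y_j\}=\sum_k a_{ij}^ky_k ,
\]
where $c_{ij}^k,a_{ij}^k$ are the structure constants. The functions $x_i$ are unique up to a
Poisson automorphism which is a convergent product of Hamiltonian flows.
\end{thm}

{\it Remarks.}

1. The main theorem of \cite{Zung} is the existence statement of Theorem \ref{thm:Poisson}
for $\cA=\bbK\{z_1,\dots,z_n\}$. Here $\cA$ may be singular and need not be reduced. Moreover,
a closed subalgebra of an analytic Lie algebra is again one. Theorem \ref{thm:main} therefore
also applies to the functions invariant under an arbitrary group of Poisson automorphisms.

2. The closedness hypothesis cannot be dropped. On $\bbC^3\times\bbC^2$, consider the vector
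fields $(M(t)x,0)$, where $M(t)$ is a polynomial matrix which is skew for
$q=x_1^2+(1+t_1)x_2^2+(1+t_2)x_3^2$. Their linear parts form $\mathfrak{so}(3,\bbC)$. A lift
of this algebra would contain a nonzero nilpotent skew matrix, and so give an isotropic vector
of $q$ over $\bbC(t_1,t_2)$. But $q$ is anisotropic over this field.

3. Statement (a) extends to $\fg\oplus\bbK$, by (b) with $N=\fL$. It extends to no other
finite-dimensional Lie algebra $\mathfrak h$. Indeed, by \cite{Zus}, if $\mathfrak h$ is not
of the form $\fg$ or $\fg\oplus\bbK$ (with $\fg$ semisimple, possibly zero), there is a
non-exact $2$-cocycle $\omega$ with values in a finite-dimensional module $W$. Deform the
bracket of $(\mathfrak h\ltimes W)\otimes\bbK[\epsilon]/(\epsilon^2)$ by $\epsilon\omega$.
This is an analytic Lie algebra (see Section \ref{sec:examples}), and the inclusion of
$\mathfrak h$ modulo $\epsilon$ does not lift.
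\\

We turn to singular foliations. A Lie--Rinehart algebra over an analytic local algebra $\cB$
is a $\cB$-module $\cL$ with a $\bbK$-Lie bracket and a $\cB$-linear Lie homomorphism
$\rho:\cL\to\mathrm{Der}(\cB)$ such that $[a,fb]=f[a,b]+(\rho(a)f)b$. Lie algebroids
correspond to free modules. Singular foliations are the involutive submodules of
$\mathrm{Der}(\cB)$, and in general they are not free. If $\rho(\cL)$ preserves the maximal
ideal $\fm_\cB$, then $\cL/\fm_\cB\cL$ is a Lie algebra, called the isotropy algebra.

\begin{thm}\label{thm:LR}
Let $\cL$ be a finitely generated Lie--Rinehart algebra over $\cB$ such that $\rho(\cL)$
preserves $\fm_\cB$, for instance an analytic singular foliation which vanishes at the
origin. Let $\fg\ltimes\fr$ be a Levi decomposition of its isotropy algebra, and fix bases of
$\fg$ and $\fr$. These bases have representatives $s_i,v_j\in\cL$, and $\fm_\cB$ has a
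minimal system of generators $x_j$, such that
\[
[s_i,s_j]=\sum_k c_{ij}^ks_k,\qquad [s_i,v_j]=\sum_k a_{ij}^kv_k,\qquad
\rho(s_i)x_j=\sum_k b_{ij}^kx_k
\]
with constant coefficients. The elements $s_i$ are unique up to an inner automorphism.
\end{thm}

In the smooth category, a singular foliation is a finitely generated involutive module $\cF$
of germs of $C^\infty$ vector fields on $(\bbR^n,0)$. We assume that they vanish at $0$. The
isotropy algebra is $\cF/\fm\cF$, where $\fm$ now denotes the ideal of smooth germs vanishing
at $0$.

\begin{thm}\label{thm:smooth}
Let $\fg$ be a real semisimple Lie algebra.

{\rm(a)} If $\fg$ is compact, then for every smooth singular foliation $\cF$, every
homomorphism $\iota:\fg\to\cF/\fm\cF$ lifts to a homomorphism $\sigma:\fg\to\cF$. The fields
$\sigma(\xi)$ are linear in suitable smooth coordinates, and $\cF\to\cF/\fm\cF$ has a
$\fg$-equivariant section. Any two lifts of $\iota$ are conjugate by the flow of a
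time-dependent element of $\fm\cF$.

{\rm(b)} If $\fg$ is not compact, there is a smooth singular foliation with $\cF/\fm\cF=\fg$
for which no lift of the identity of $\fg$ is linearizable.
\end{thm}

{\it Remarks.}

1. Theorem \ref{thm:LR} solves the problem raised in \cite{Zung}, and contains the theorem on
Lie algebroids proved there. Theorem \ref{thm:main} goes further: it applies to any Lie
algebra of analytic vector fields vanishing at $0$ which is closed in the $\fm$-adic topology.
For the full symmetry group of a singularity, Levi subgroups were obtained by Hauser and
M\"uller \cite{HM} when the singularity is algebraic, and the conjugacy of reductive subgroups
is due to M\"uller \cite{Muller}. See also \cite{GS} for logarithmic vector fields.

2. By Theorem \ref{thm:smooth} and Nakayama's lemma, a smooth singular foliation with compact
semisimple isotropy is linearizable at the fixed point. The corresponding results for Poisson
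structures and Lie algebroids are due to Conn \cite{Conn2} and to Monnier and Zung \cite{MZ}.
For the linearization problem for foliations, see \cite{Cerveau,AZ}. We do not know whether
(a) holds for closed Lie algebras of smooth vector fields which are not modules. Note also
that (b) excludes the normal form, not the existence of a lift.

3. From \cite{Conn,Zung} we take the scheme which doubles the order of the error at each step
and converts this order into smallness by the Schwarz lemma. Their homotopy operators are
built from the linear part, and need not preserve $\fL$. We average instead along the flows of
the approximate Levi factor itself, in the spirit of \cite{GKR}. The proof of Theorem
\ref{thm:smooth}(a) is of a different kind. It adapts Kuranishi's method \cite{Kur} to maps
defined on a compact group, and uses only the inverse function theorem in Banach spaces. As in
\cite{CF}, the key input is that the first two cohomology groups of this compact group vanish.
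\\

Sections \ref{sec:formal}--\ref{sec:lemmas} contain the proof of Theorem \ref{thm:main}. We
deduce Theorems \ref{thm:Poisson} and \ref{thm:LR} in Section \ref{sec:examples}, and prove
Theorem \ref{thm:smooth} in Section \ref{sec:smooth}.

\section{Formal Levi factors by averaging}\label{sec:formal}

Write $\cA=\cO/I$, where $\cO=\bbK\{z_1,\dots,z_n\}$ has maximal ideal $\fn$ and
$I\subset\fn^2$. Denote by $[f]$ the class of $f\in\cO$ in $\cA$. We first move the problem to
$(\bbK^n,0)$, where the Schwarz lemma is available. The price is that the bracket is no longer
skew-symmetric.

Let $\fE$ be the space of pairs $(Y,f)$, where $Y$ is a germ of analytic vector field and $f$
a germ of analytic function, both vanishing at $0$. For $a=(Y,f)$ put
\[
a\cdot(Y',f')=L_a(Y',f')=([Y,Y'],Yf').
\]
Thus $L_a$ is the Lie derivative along $Y$, and $\exp L_a$ is the pull-back by the time-one
flow of $Y$. The operator $L_a$ is a derivation of the product, and $L_{a\cdot b}=[L_a,L_b]$.
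In other words, $\fE$ is a left Leibniz algebra. If $\fE_k$ denotes the space of pairs
vanishing to order at least $k$, then
\begin{equation}\label{eq:orders}
\fE_j\cdot\fE_k\subset\fE_{j+k-1}.
\end{equation}
Define
\[
\fS=\{(Y,f)\in\fE:\ [f]\in\fL,\ \ [Yz_i]=X_{[f]}[z_i]\text{ for all }i\},
\qquad \fS_k=\fS\cap\fE_k .
\]
If $(Y,f)\in\fS$, then $[Yh]=X_{[f]}[h]$ for polynomials $h$, and hence for all $h\in\cO$ by
Krull's theorem. So $Y$ preserves $I$ and induces $X_{[f]}$. It follows that $\fS$ is a
subalgebra, and that $p:\fS\to\fL$, $(Y,f)\mapsto[f]$, is a surjective homomorphism. By (A2)
and the closedness of $\fL$, we have $\fS=\bigcap_k(\fS+\fE_k)$. Membership in $\fS$ can
therefore be tested on finite jets. In particular, $\fS$ is preserved by $\exp L_a$ for
$a\in\fS$, and by integration of families which are holomorphic and bounded on a common
neighborhood of $0$.

We need Levi's theorem for Leibniz algebras \cite{Barnes}, in the following form.

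\begin{lemma}\label{lem:finite}
If $S\to Q$ is a surjective homomorphism of finite-dimensional left Leibniz algebras, then
every homomorphism $\fg\to Q$ lifts to $S$.
\end{lemma}

{\it Proof.} Passing to the fiber product, we may assume that $Q=\fg$. The kernel $J$ of
$a\mapsto L_a$ maps into the center of $\fg$, which is zero. So the Lie algebra $S/J$ surjects
onto $\fg$, and Levi's theorem gives a section $\fg\to S/J$. It makes $S$ a $\fg$-module, and
by Weyl's theorem it has an equivariant lift $s:\fg\to S$. Equivariance means exactly that
$s(\xi)\cdot s(\eta)=s([\xi,\eta])$. \hfill$\square$\\

For a linear map $s:\fg\to\fS$, denote its vector field component by $Y^s$. We call $s$ a
\emph{$k$-homomorphism} if it induces a homomorphism into $\fS/\fS_k$. For $k\ge2$, the linear
part $A$ of $Y^s$ is then a representation of $\fg$ on $\fn/\fn^2$. We regard a coordinate
system as a linear section $j:\fn/\fn^2\to\fn$. We call $(s,j)$ a \emph{$k$-pair} if $s$ is a
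$k$-homomorphism and $j$ is equivariant modulo $\fn^k$. The second condition says that, in the
coordinates $j$, the field $Y^s-A$ has order at least $k$.

If $\bbK=\bbR$, we complexify all spaces and linear maps. Let $G$ be the simply connected
compact group whose Lie algebra is a compact real form of the complex algebra $\fg_\bbC$ (where
$\fg_\bbC=\fg$ if $\bbK=\bbC$). If $\bbK=\bbR$, we choose this form stable under complex
conjugation. Let $dg$ be the normalized Haar measure. For $g$ outside the cut locus of the
identity, which has measure zero, let $\lambda_g$ be the shortest vector in $\mathrm{Lie}(G)$
with $\exp\lambda_g=g$. The function $\lambda$ is bounded, and $\lambda_{g^{-1}}=-\lambda_g$,
so
\begin{equation}\label{eq:odd}
\int_G\lambda_g\,dg=0 .
\end{equation}
Let $(e_i)$ and $(e^i)$ be bases of $\fg$ which are dual for the Killing form. Then
$\sum_i[e_i,[e^i,\xi]]=\xi$.

Given a $k$-pair $(s,j)$, define a new pair $(s',j')$ by
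\begin{align}
\hat s(\xi)&=\int_G\exp\big(L_{s(\lambda_g)}\big)\,s(\Ad_g^{-1}\xi)\,dg,\label{eq:average}\\
s'(\xi)&=2\hat s(\xi)-\sum_i\hat s(e_i)\cdot\hat s([e^i,\xi]),\label{eq:newton}\\
j'(v)&=\int_G\exp\big(Y^{s'}(\lambda_g)\big)\,j(g^{-1}v)\,dg.\label{eq:bochner}
\end{align}
If $\bbK=\bbR$, we take the real parts of the right-hand sides of (\ref{eq:newton}) and
(\ref{eq:bochner}). The vector fields in these formulas form bounded families and vanish at
$0$, so their flows up to time one exist on a common neighborhood of $0$. Hence $s'$ and $j'$
are analytic germs, and $s'$ takes values in $\fS$.

\begin{lemma}\label{lem:step}
If $(s,j)$ is a $k$-pair with $k\ge2$, then $(s',j')$ is a $(2k-1)$-pair, and the differences
$s'-s$ and $j'-j$ have order at least $k$.
\end{lemma}

The proof is given in Section \ref{sec:lemmas}. Put $k_l=2^l+1$, so that $k_{l+1}=2k_l-1$, and
let $\iota:\fg\to\fL/\fL_k$ be a homomorphism. Choose $l$ with $k_l\ge k$. Lemma
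\ref{lem:finite} gives a $k_l$-homomorphism $s_l$ which lifts $\iota$. Weyl's theorem, applied
to $\fn/\fn^{k_l}\to\fn/\fn^2$, completes it to a $k_l$-pair $(s_l,j_l)$. We then iterate,
putting $(s_{l+1},j_{l+1})=(s_l',j_l')$. All the $s_l$ lift $\iota$ and have the same linear
part $A$, and the sequence $(s_l,j_l)$ converges formally.

\section{Proof of convergence}\label{sec:convergence}

The group $G$ acts linearly on $\bbC^n$ through $A$. Fix $G$-invariant Hermitian norms on
$\bbC^n$ and $\fg_\bbC$, invariant also under conjugation if $\bbK=\bbR$. Denote by $B_r$ the
open ball of radius $r$ in $\bbC^n$. If $s$, written in the coordinates $j$, is holomorphic on
$B_r$, put
\[
\|s\|_{j,r}=\sup\{|Y(z)|+|f(z)|:\ z\in B_r,\ (Y,f)=s(\xi),\ |\xi|\le1\}.
\]
Let $\delta_l=l^{-2}$.

\begin{lemma}\label{lem:estimate}
For every $M$ there is $l_*$, depending only on $M$, $\fg$ and $A$, with the following
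property. Let $l\ge l_*$ and $1\le r\le2$, and let $(s,j)$ be a $k_l$-pair with linear part $A$
and $\|s\|_{j,r}\le M$. Then the change of coordinates from $j$ to $j'$ is defined on
$B_{r-7\delta_l}$, is $2^{-l}$-close to the identity there in the $C^1$ norm, and its image
contains $B_{r-8\delta_l}$. Moreover,
\[
\|s'\|_{j',r-8\delta_l}\le\|s\|_{j,r}+2^{-l}.
\]
\end{lemma}

This lemma is also proved in Section \ref{sec:lemmas}. It yields the following proposition,
from which Theorem \ref{thm:main}(a) follows by composing with $p$.

\begin{prop}\label{prop:lift}
Every homomorphism $\iota:\fg\to\fL/\fL_k$ lifts to a homomorphism $s:\fg\to\fS$ such that
$Y^s$ is linear in some analytic coordinate system.
\end{prop}

{\it Proof.} Let $M-2$ be the norm of $(A,0)$ on $B_2$. Choose $l_0\ge\max(l_*,3)$ such that
$(s_{l_0},j_{l_0})$ is defined and $8\sum_{l\ge l_0}\delta_l<1$. Multiplying $j$ by a positive
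constant is compatible with (\ref{eq:average})--(\ref{eq:bochner}). If this constant is large,
then $s_{l_0}$ is close to $(A,0)$ on $B_2$ in the rescaled coordinates. We may therefore
assume that $\|s_{l_0}\|_{j_{l_0},2}\le M-1$.

Put $r_{l_0}=2$ and $r_{l+1}=r_l-8\delta_l$, so that $r_l>1$. By induction, Lemma
\ref{lem:estimate} gives $\|s_l\|_{j_l,r_l}\le M$ for all $l\ge l_0$. Since
$\sum_{l\ge l_0}2^{-l}\le1/4$, the change of coordinates from $j_{l_0}$ to $j_l$ is defined on
$B_{1/2}$ and maps it into $B_1$. Its Jacobian matrix and the inverse of this matrix are
bounded independently of $l$. So $s_l$ and $j_l$, written in the fixed coordinates $j_{l_0}$,
are uniformly bounded on $B_{1/2}$. Each of their Taylor coefficients is eventually constant,
and Cauchy's inequalities show that the formal limits $s$ and $j$ converge. Since $\fS$ is
closed, $s$ takes values in $\fS$. Finally, $(s,j)$ is a $k_l$-pair for every $l$, so $s$ is a
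homomorphism and $Y^s=A$ in the coordinates $j$. \hfill$\square$

\section{Linearization and conjugacy}\label{sec:conjugacy}

Let $\sigma:\fg\to\fL$ be a homomorphism. Its image is itself an analytic Lie algebra, and it
meets $\fm^k$ trivially for large $k$. Applying Proposition \ref{prop:lift} to this image, we
obtain a homomorphism $s:\fg\to\fS$ with $p\circ s=\sigma$, and coordinates in which $Y^s=A$ is
linear. We use these coordinates throughout the section.\\

{\it Proof of Theorem \ref{thm:main}(b).} The preimage of $N$ in $\cO$ is closed and invariant
under $A$. It is therefore invariant (after complexification, if $\bbK=\bbR$) under the linear
action of $G$. Take any linear map from $N/(N\cap\fm^k)$ to this preimage which lifts the
identity. Average it over $G$, take the real part if $\bbK=\bbR$, and project to $\cA$. The
result is an equivariant section. \hfill$\square$\\

For part (c) we use the integral form of Whitehead's first lemma.

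\begin{lemma}\label{lem:whitehead}
Let $W$ be a finite-dimensional $G$-module, or the space of smooth vector fields on a
$G$-manifold, and let $w$ be a $1$-cocycle of $\mathrm{Lie}(G)$ with values in $W$. Then
$w(\xi)=-\xi\cdot\gamma$, where
\[
\gamma=\int_G\int_0^1\exp(t\lambda_g)\cdot w(\lambda_g)\,dt\,dg .
\]
\end{lemma}

{\it Proof.} Consider the $W$-valued $1$-form on $G$ whose value at $g$ on the left-invariant
field $\xi$ is $g\cdot w(\xi)$. It is closed, so it has a primitive $c$ with $c(e)=0$. We have
$c(gh)=c(g)+g\cdot c(h)$, and the inner integral above is $c(g)$. Integration over $h$ gives
$\gamma=c(g)+g\cdot\gamma$. Now differentiate at $g=e$. \hfill$\square$\\

{\it Proof of Theorem \ref{thm:main}(c).} Lift $\sigma'$ in the same way to a homomorphism
$u_0:\fg\to\fS$. Since $\fn/\fn^2=\fm/\fm^2$, the field $Y^{u_0}-A$ has order at least
$k_0=2$. Suppose that $u_l:\fg\to\fS$ is a homomorphism such that $w=Y^{u_l}-A$ has order at
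least $k_l$. Put
\[
\gamma_l=\int_G\int_0^1\exp\big(tL_{s(\lambda_g)}\big)u_l(\lambda_g)\,dt\,dg\in\fS,
\qquad u_{l+1}=\exp(-L_{\gamma_l})\,u_l ,
\]
replacing $\gamma_l$ by its real part if $\bbK=\bbR$. Then $u_{l+1}$ is again a homomorphism.

Modulo $\fE_{k_l}$ we have $s(\xi)\cdot u_l(\eta)\equiv u_l([\xi,\eta])$. So the integrand is
congruent to $u_l(\lambda_g)$, and $\gamma_l\in\fS_{k_l}$ by (\ref{eq:odd}). Let $\Gamma$ be
the vector field component of $\gamma_l$. By (\ref{eq:odd}) again, $\Gamma$ is given by the
same integral with $w$ in place of $u_l$. Modulo order $k_{l+1}$, the map $w$ is a cocycle for
the action $\ad A$, and Lemma \ref{lem:whitehead} gives $w\equiv[\Gamma,A]$. Hence
$Y^{u_{l+1}}\equiv A+w-[\Gamma,A]\equiv A$ modulo order $k_{l+1}$, and the induction continues.

Let $\varphi_l$ be the time-one flow of $-\Gamma$, so that $u_{l+1}=\varphi_l^*u_l$. To prove
convergence, fix a large $l_0$ and rescale the coordinates so that $\|u_{l_0}\|_2\le M-1$, with
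$M$ as in Proposition \ref{prop:lift}. Suppose that $\|u_l\|_r\le M$, where $1\le r\le2$. The
operators $\exp(tL_{s(\lambda_g)})$ are pull-backs by unitary maps, so $\gamma_l$ is bounded on
$B_r$ by a constant independent of $l$ and $l_0$. By the Schwarz lemma, it is
$O(\exp(-2^{l-1}\delta_l))$ on $B_{r-\delta_l}$. By Cauchy's inequalities, if $l_0$ is large
enough, then $\varphi_l$ maps $B_{r-3\delta_l}$ into $B_r$, it is $2^{-l}$-close to the
identity there in the $C^1$ norm, and $\|u_{l+1}\|_{r-3\delta_l}\le\|u_l\|_r+2^{-l}$. These
estimates persist for all $l\ge l_0$, with radii larger than $1$. Thus
$\varphi_0\circ\cdots\circ\varphi_l$ converges uniformly near $0$ to a diffeomorphism
$\varphi$ tangent to the identity.

The pull-back $\varphi^*$ preserves $I$ and $\fS$, as one checks on finite jets. It induces the
inner automorphism $\Phi$ with $a_l=-p(\gamma_l)\in\fL_{k_l}$. The vector field component of
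$\varphi^*u_0$ is $A$, so $\tau=\Phi\circ\sigma'$ satisfies $X_{\tau(\xi)}=X_{\sigma(\xi)}$. By
(A1), $\tau-\sigma$ takes values in the center of $\fL$. Two homomorphisms with this property
agree on $[\fg,\fg]=\fg$. \hfill$\square$

\section{Proof of the two technical lemmas}\label{sec:lemmas}

{\it Proof of Lemma \ref{lem:step}.} We first work over $\bbC$, in the finite-dimensional
algebra $S=\fS/\fS_{2k-1}$. By (\ref{eq:orders}), the ideal $W=\fS_k/\fS_{2k-1}$ satisfies
$W\cdot W=0$. By Lemma \ref{lem:finite} we can write $s=\sigma+w$, where $\sigma:\fg\to S$ is a
homomorphism and $w$ takes values in $W$. The representation $L_\sigma$ integrates to an action
of $G$ on $S$.

The operator $L_{w(\lambda)}$ maps $S$ into $W$ and kills $W$, while $L_{\sigma(\lambda)}$
preserves $W$. Duhamel's expansion therefore stops after the first-order term:
\[
\exp L_{s(\lambda)}=(1+L_{v(\lambda)})\exp L_{\sigma(\lambda)},\qquad
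v(\lambda)=\int_0^1\exp(tL_{\sigma(\lambda)})\,w(\lambda)\,dt\in W .
\]
Substituting in (\ref{eq:average}), we find $\hat s=\sigma_1+w_0$, where
\[
\sigma_1=(1+L_\gamma)\sigma,\qquad \gamma=\int_Gv(\lambda_g)\,dg,\qquad
w_0(\xi)=\int_Gg\cdot w(\Ad_g^{-1}\xi)\,dg .
\]
Since $1+L_\gamma=\exp L_\gamma$ is an automorphism of $S$, the map $\sigma_1$ is a
homomorphism. It acts on $W$ in the same way as $\sigma$. Thus $w_0$, $\hat s$ and $s'$ are all
equivariant for the action $L_{\sigma_1}$.

The product of vector field components is skew-symmetric, so the equivariance of $w_0$ gives
\[
[Y^{\hat s}(\xi),Y^{\hat s}(\eta)]=Y^{\sigma_1}([\xi,\eta])+2Y^{w_0}([\xi,\eta]).
\]
By (\ref{eq:newton}), it follows that $Y^{s'}=Y^{\sigma_1}$. Left multiplication depends only
on the vector field component. Hence
\[
s'(\xi)\cdot s'(\eta)=\sigma_1(\xi)\cdot s'(\eta)=s'([\xi,\eta]),
\]
and $s'$ is a $(2k-1)$-homomorphism. Modulo $W$ we have $\hat s=\sigma$, and therefore
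$s'=\sigma=s$.

If $\bbK=\bbR$, the conjugate of $s'$ has the same two properties. Because $W\cdot W=0$, the
maps with these properties form an affine space, so the real part of $s'$ is one of them.

Finally, $Y^{s'}$ defines a representation on $\cO/\fn^{2k-1}$, and modulo $\fn^{2k-1}$
Formula (\ref{eq:bochner}) is the average of $j$ over $G$. So $j'$ is equivariant modulo
$\fn^{2k-1}$. It agrees with $j$ modulo $\fn^k$, where $j$ was already equivariant. Both
properties pass to the real part. \hfill$\square$\\

{\it Proof of Lemma \ref{lem:estimate}.} We work in the coordinates $j$ and write
$\delta=\delta_l$. If $h$ is holomorphic on $B_R$, with $\delta<R\le2$, and has order at least
$2^l$, the Schwarz lemma gives
\begin{equation}\label{eq:schwarz}
\sup_{B_{R-\delta}}|h|\le\epsilon_l\sup_{B_R}|h|,\qquad \epsilon_l=\exp(-2^{l-1}/l^2).
\end{equation}
Call a quantity \emph{negligible} if it is at most $Cl^C\epsilon_l$, where $C$ depends only on
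$M$, $\fg$ and $A$. For large $l$, a negligible quantity is smaller than both $\delta$ and
$2^{-l}$. Taking real parts does not increase any of the norms below.

By (\ref{eq:schwarz}), $Y^s-A$ is negligible on $B_{r-\delta}$. By Cauchy's inequalities, so is
its derivative on $B_{r-2\delta}$. The flow of $A(\lambda_g)$ is unitary. By Gronwall's lemma,
the flow of $Y^s(\lambda_g)$ up to time one maps $B_{r-3\delta}$ into $B_{r-2\delta}$, and its
Jacobian matrix differs from a unitary matrix by a negligible amount. So $\hat s$ is bounded by
a constant on $B_{r-3\delta}$, and $s'$ is bounded by a constant times $\delta^{-1}$ on
$B_{r-4\delta}$. By Lemma \ref{lem:step} and (\ref{eq:schwarz}), $s'-s$ is negligible on
$B_{r-5\delta}$.

In particular, $Y^{s'}-A$ is negligible on $B_{r-5\delta}$. On $B_{r-6\delta}$, the time-one
flow of $Y^{s'}(\lambda_g)$ therefore differs negligibly from that of $A(\lambda_g)$. If
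$Y^{s'}$ is replaced by $A$, Formula (\ref{eq:bochner}) gives back $j$. Thus the change of
coordinates $\theta$ differs negligibly from the identity on $B_{r-6\delta}$, and also in the
$C^1$ norm on $B_{r-7\delta}$. By the contraction principle, $\theta$ is injective on
$B_{r-7\delta}$ and its image contains $B_{r-8\delta}$. In the new coordinates a pair $(Y,f)$
becomes $(D\theta\,Y,f)\circ\theta^{-1}$. Hence $\|s'\|_{j',r-8\delta}$ exceeds $\|s\|_{j,r}$
by at most a negligible amount. \hfill$\square$

\section{Poisson structures and Lie--Rinehart algebras}\label{sec:examples}

{\it Proof of Theorem \ref{thm:Poisson}.} Take $\fL=\fm$ and $X_a=\{a,\cdot\}$. Condition (A2)
holds because $\{\fm^k,\fm\}\subset\fm^k$. Theorem \ref{thm:main}(a) with $k=2$ gives the
$x_i$. Part (b), with $N=\fm$ and $k=2$, gives an equivariant section, and its restriction to
$\fr$ gives the $y_j$. The action of $a$ on $\fm/\fm^2$ depends only on $a$ modulo $\fm^2$, so
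part (c) gives uniqueness. \hfill$\square$\\

{\it Proof of Theorem \ref{thm:LR}.} Let $\cA=\cB\oplus\cL$, where the product of two elements
of $\cL$ is zero. Since $\cL$ is finitely generated, $\cA$ is an analytic local algebra, and
$\fm^k=\fm_\cB^k\oplus\fm_\cB^{k-1}\cL$. Take $\fL=\cL$ and
\[
X_a(f+b)=\rho(a)f+[a,b]\qquad(f\in\cB,\ a,b\in\cL).
\]
By the Leibniz rule, $X_a$ is a derivation, and $X$ is a representation satisfying (A1). For
$h\in\fm_\cB^k$ we have $[ha,b]=h[a,b]-(\rho(b)h)a\in\fm_\cB^k\cL$. Hence
$X_a(\fm)\subset\fm^{k+1}$ for $a\in\fL_{k+1}$, which proves (A2).

The quotient $\fL/\fL_2$ is the isotropy algebra, and $\fL_2$ acts trivially on $\fm/\fm^2$.
Theorem \ref{thm:main}(a) gives the $s_i$. Part (b), with $k=2$ and with $N=\cL$ and
$N=\fm_\cB$ in turn, gives the $v_j$ and the $x_j$. Part (c) gives uniqueness.
\hfill$\square$\\

In particular, the analytic vector fields vanishing at $0$ form an analytic Lie algebra, and so
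does each of their closed subalgebras.

\section{Smooth singular foliations}\label{sec:smooth}

Let $\fg$ be compact, and let $G$ be its simply connected group, with a bi-invariant metric. We
identify $\fg$ with the left-invariant vector fields, and now let $(e_i)$ be an orthonormal
basis. Recall that $H^1(G,\bbR)=H^2(G,\bbR)=0$. Fix an integer $q>\dim G+1$, and write
$\|\cdot\|_q$ for the norm of the Sobolev space $H^q$ on $G$.

We will construct the orbit maps $G\to\bbR^n$ of the desired action one at a time, as solutions
of an elliptic system. The bracket of $\cF$ need not lift to a Lie bracket on a free module.
For this reason we need projections which are compatible with the anchor, and we begin with
these.

Let $W$ be a finite-dimensional vector space, and $\omega$ an $\End W$-valued $1$-form on $G$
of class $H^q$. On $W$-valued forms, put
\[
d_\omega=d+\omega\wedge,\qquad d_\omega^*=d^*-\sum_i\omega(e_i)\,i_{e_i},\qquad
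\Delta_\omega=d_\omega d_\omega^*+d_\omega^*d_\omega .
\]
No metric on $W$ is involved. Let $(W',\omega')$ be a second such pair, and let
$\Theta:G\to\Hom(W,W')$ be of class $H^{q+1}$. With $Z=d\Theta+\omega'\Theta-\Theta\omega$ we
have
\begin{equation}\label{eq:intertwine}
d_{\omega'}\Theta-\Theta d_\omega=Z\wedge,\qquad
d_{\omega'}^*\Theta-\Theta d_\omega^*=-\sum_iZ(e_i)\,i_{e_i}.
\end{equation}

Let $\omega_0$ be a representation of $\fg$ on $W$, viewed as a left-invariant flat connection.
It is gauge equivalent to $0$, so by (\ref{eq:intertwine}) ordinary Hodge theory applies to it.
Denote by $\Pi$ the Hodge projection onto $d_{\omega_0}$-exact forms. For $\omega$ close to
$\omega_0$, the operator $\Delta_\omega:H^{q+1}\to H^{q-1}$ is invertible on $2$-forms, and
$T_\omega=d_\omega d_\omega^*\Delta_\omega^{-1}$ is close to $T_{\omega_0}=\Pi$. Hence
\[
P_\omega=\frac1{2\pi i}\oint_{|\zeta-1|=1/2}(\zeta-T_\omega)^{-1}d\zeta
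\]
is a real projection on $2$-forms of class $H^{q-1}$. It depends smoothly on $\omega$, its
construction commutes with left translations, and $P_{\omega_0}=\Pi$. When
$\|P_\omega-\Pi\|<1$, the equation $\Pi P_\omega F=0$ implies $P_\omega F=0$.

\begin{lemma}\label{lem:natural}
If $\omega$ and $\omega'$ are close enough to fixed representations $\omega_0$ and $\omega_0'$,
then the norm of $P_{\omega'}\Theta-\Theta P_\omega$ on $H^{q-1}$ is at most $C\|Z\|_q$.
\end{lemma}

{\it Proof.} By (\ref{eq:intertwine}), the operators
$\Delta_{\omega'}\Theta-\Theta\Delta_\omega$ and
$d_{\omega'}d_{\omega'}^*\Theta-\Theta d_\omega d_\omega^*$ have norm $O(\|Z\|_q)$ from
$H^{q+1}$ to $H^{q-1}$. Now use the identity
$S'^{-1}\Theta-\Theta S^{-1}=-S'^{-1}(S'\Theta-\Theta S)S^{-1}$. For $S=\Delta_\omega$ it gives
the required bound for $T_{\omega'}\Theta-\Theta T_\omega$. For $S=\zeta-T_\omega$ it then gives
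the bound for the resolvents, and we integrate over $\zeta$. \hfill$\square$\\

Put $V=\bbR^n$ and $\fl=\cF/\fm\cF$. By Nakayama's lemma, representatives of a basis of $\fl$
generate $\cF$. They define a smooth family $\rho_x\in\Hom(\fl,V)$, with $\rho_0=0$. The
elements of $\cF$ are the fields $\rho b$, where $b$ is a smooth $\fl$-valued germ, and the
class of $\rho b$ in $\fl$ is $b(0)$. Write $\rho'_x(v)$ for the derivative of $\rho$ at $x$ in
the direction $v$. By involutivity, there is a smooth family $c_x\in\Hom(\wedge^2\fl,\fl)$ such
that
\begin{equation}\label{eq:structure}
\rho'(\rho b)b'-\rho'(\rho b')b=\rho\,c(b,b')\qquad(b,b'\in\fl),
\end{equation}
and $c_0$ is the bracket of $\fl$. For $\fl$-valued germs, put
$\langle b,b'\rangle=Db'(\rho b)-Db(\rho b')+c(b,b')$. Then
$\rho\langle b,b'\rangle=[\rho b,\rho b']$.

For a map $u:G\to V$ close to $0$ and an $\fl$-valued $1$-form $a$ on $G$, define
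\[
E=du-\rho_ua,\qquad F(\xi,\eta)=da(\xi,\eta)+c_u(a\xi,a\eta).
\]
Define also connection forms on $\fl$ and on $V$ by
\[
\alpha(\xi)=c_u(a\xi,\cdot\,),\qquad \beta(\xi)=-\rho'_u(\cdot)\,a\xi .
\]
At $(u,a)=(0,\iota)$ we have $E=0$ and $F=0$. The corresponding forms $\alpha_0=\ad\circ\iota$
and $\beta_0$ are representations; for $\beta_0$ this follows by differentiating
(\ref{eq:structure}) at $0$. For any $(u,a)$, substitute $du=E+\rho_ua$ and use
(\ref{eq:structure}). With $\Theta=\rho_u$, this gives
\begin{equation}\label{eq:bianchi}
d_\beta E=-\Theta F,\qquad Z:=d\Theta+\beta\Theta-\Theta\alpha=\rho'_u(E).
\end{equation}

Fix smooth germs $s:V\to\Hom(\fg,\fl)$ and $R:V\to\Hom(\wedge^2\fg,\fl)$ with $s(0)=\iota$,
$R(0)=0$ and $\rho R=0$. For the existence of $\sigma$ one can take $s=\iota$ and $R=0$; the
general case serves for uniqueness. Put $\tilde F=F-R\circ u$, and consider the system
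\begin{equation}\label{eq:system}
u(e)=x,\qquad \Pi E=0,\qquad \Pi(a-s\circ u)=0,\qquad \Pi P_\alpha\tilde F=0,
\end{equation}
where $\Pi$ refers to $\beta_0$ or $\alpha_0$, as appropriate.

\begin{prop}\label{prop:elliptic}
For small $x$, System (\ref{eq:system}) has a unique solution $(u_x,a_x)$ near $(0,\iota)$ in
$H^{q+1}\times H^q$, and it depends smoothly on $x$. Put $\tilde s(x)=a_x|_e\in\Hom(\fg,\fl)$.
Then $\sigma=\rho\tilde s$ is a homomorphism $\fg\to\cF$ which lifts $\iota$, and it generates
a local action $x\cdot g=u_x(g)$ of $G$.
\end{prop}

{\it Proof.} The four left-hand sides of (\ref{eq:system}) define a smooth map into the product
of $V$ with the spaces of exact forms of classes $H^q$, $H^q$ and $H^{q-1}$. Its derivative at
$(0,\iota)$ is
\[
(\dot u,\dot a)\longmapsto\big(\dot u(e),\ d_{\beta_0}\dot u,\ \Pi\dot a+\ell_1\dot u,\
d_{\alpha_0}\dot a+\ell_2\dot u\big),
\]
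with bounded operators $\ell_1,\ell_2$. The first two components are an isomorphism in
$\dot u$, because a parallel section is determined by its arbitrary value at $e$. For fixed
$\dot u$, the last two are an isomorphism in $\dot a$, because $H^1(G,\bbR)=0$. The inverse
function theorem now gives $(u_x,a_x)$, with uniqueness in a ball around $(0,\iota)$.

We claim that $E=0$ when $x$ is small. Since $\Pi E=0$ and $H^1(G,\bbR)=0$, we have
$\|E\|_q\le C\|d_{\beta_0}E\|_{q-1}$. Write
\[
d_{\beta_0}E=P_\beta d_\beta E+(\Pi d_{\beta_0}-P_\beta d_\beta)E .
\]
As $x\to0$, the last term is $o(1)\|E\|_q$ in $H^{q-1}$. Next, $\Theta F=\Theta\tilde F$ and
$P_\alpha\tilde F=0$, so (\ref{eq:bianchi}) gives
\[
P_\beta d_\beta E=-(P_\beta\Theta-\Theta P_\alpha)\tilde F .
\]
By Lemma \ref{lem:natural} and (\ref{eq:bianchi}), the norm of this term is at most
$C\|E\|_q\|\tilde F\|_{q-1}=o(1)\|E\|_q$. Thus $\|E\|_q\le o(1)\|E\|_q$, which proves the claim.

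Left translations preserve the Sobolev norms, the point $(0,\iota)$ and the last three
equations of (\ref{eq:system}). By uniqueness, the translate of $(u_x,a_x)$ by $h\in G$ is the
solution associated with the point $u_x(h)$. Hence
\[
u_x(hg)=u_{u_x(h)}(g),\qquad a_x=\tilde s\circ u_x .
\]
The equation $E=0$ now says that each $\xi\in\fg$ is $u_x$-related to
$\sigma(\xi)=\rho\tilde s(\xi)\in\cF$. Brackets of related fields are related, and evaluation
at $e$ gives $[\sigma(\xi),\sigma(\eta)](x)=\sigma([\xi,\eta])(x)$. Finally,
$\tilde s(0)=\iota$. \hfill$\square$\\

{\it Proof of Theorem \ref{thm:smooth}(a).} Proposition \ref{prop:elliptic} gives a lift. Any
lift $\sigma$ integrates to an action of $G$ near the fixed point $0$, because $G$ is compact
and simply connected. By Bochner's theorem, this action is linear in suitable coordinates.

The pull-back of $\rho b$ by the flow of $\rho b'$ is $\rho b_t$, where $b_t$ solves the linear
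transport equation $\partial_tb_t=\langle b',b_t\rangle$ with $b_0=b$. This solution depends
smoothly on parameters, and $b_t(0)=\exp(t\ad b'(0))\,b(0)$. Averages of such pull-backs
therefore stay in $\cF$. In particular, averaging a linear section of $\cF\to\fl$ over $G$
gives an equivariant section.

Let $\sigma_i=\rho s_i$, $i=0,1$, be two lifts of $\iota$, and put
$R_i(\xi,\eta)=\langle s_i\xi,s_i\eta\rangle-s_i[\xi,\eta]$. Then $\rho R_i=0$ and $R_i(0)=0$.
Apply Proposition \ref{prop:elliptic} to the data $(1-t)(s_0,R_0)+t(s_1,R_1)$. Its proof is
uniform in $t\in[0,1]$, and gives a smooth family of lifts $\rho\tilde s_t$. For $t=i$, let $u$
be an orbit map of $\sigma_i$ and let $a=s_i\circ u$. Then $E=0$ and $F=R_i\circ u$, so $(u,a)$
solves (\ref{eq:system}). By uniqueness, the family $\sigma_t:=\rho\tilde s_t$ joins $\sigma_0$
to $\sigma_1$.

The derivative $\dot\sigma_t$ is a cocycle for $\sigma_t$, with values in $\fm\cF$. Lemma
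\ref{lem:whitehead} gives $\dot\sigma_t=[\gamma_t,\sigma_t]$. By the observation on pull-backs,
$\gamma_t$ belongs to $\fm\cF$, with coefficients which are smooth in $(t,x)$. If $\varphi_t$
is the flow of $-\gamma_t$, then $\varphi_t^*\sigma_t$ is constant in $t$, so
$\varphi_1^*\sigma_1=\sigma_0$. \hfill$\square$\\

{\it Proof of Theorem \ref{thm:smooth}(b).} We perturb the adjoint action by flat terms, as in
the examples of \cite{GuSt,Weinstein,CG}. Let $H$ be the adjoint group of $\fg$. Since $\fg$ is
not compact, there is $h\ne0$ such that $\ad h$ is diagonalizable over $\bbR$. Choose $\mu>0$
smaller than the least positive eigenvalue of $\ad h$. Let $\Omega\subset\fg$ be the invariant
open set of those $y$ for which no eigenvalue of $\ad y$ has real part $\mu$. For $y\in\Omega$,
let $N_y\subset\fg$ be the spectral subspace of $\ad y$ for the eigenvalues of real part greater
than $\mu$. Fix a Euclidean structure on $\fg$, and let $J(y,g)>0$ be the factor by which
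$\Ad_g:N_y\to N_{\Ad_gy}$ multiplies volumes. Then $\log J$ is a smooth additive cocycle on
$\Omega\times H$.

Let $\chi\ge0$ be a smooth invariant function on $\fg$, supported in $\Omega\setminus\{0\}$,
with $\chi(h)=1$. A bump function of the coefficients of the characteristic polynomial of
$\ad y$ will do. If $\epsilon_j>0$ decreases fast enough, the series
\[
\kappa(y,g)=\sum_{j\ge1}\epsilon_j\,\chi(2^jy)\log J(2^jy,g)
\]
converges in $C^\infty(\fg\times H)$. Its sum is a cocycle, and it is flat along $y=0$. So
$g\cdot(y,z)=(\Ad_gy,\ z+\kappa(y,g))$ is a smooth action of $H$ on $\fg\times\bbR$. Let $\cF$
be the foliation which it generates at the origin. The linear part of the action is the sum of
the adjoint and the trivial representations. It is faithful, so $\cF/\fm\cF=\fg$.

At $y=2^{-i}h$, $i\ge1$, the group $\exp(th)$ fixes $y$ and translates $z$ with speed
\[
\sum_j\epsilon_j\,\chi(2^{j-i}h)\,\mathrm{tr}\big(\ad h|_{N_{2^{j-i}h}}\big).
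\]
All the terms are nonnegative, and the term $j=i$ is positive. The dimension of the orbit of
$(2^{-i}h,0)$ thus exceeds that of the adjoint orbit of $h$ by one. Adjoint orbits of $\fg$ are
symplectic, so this dimension is odd.

A lift of the identity of $\fg$ generates $\cF$, by Nakayama's lemma, and has the linear part
described above. If it were linearizable, all the leaves near the origin would have even
dimension. This is a contradiction. \hfill$\square$

\end{document}
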